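\documentclass{article}
\usepackage{latexsym,amssymb}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Out}{{\rm Out}}
\newcommand{\IBr}{{\rm IBr}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\PSU}{{\rm PSU}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Alt}{{\rm Alt}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\begin{document}
\begin{center}
{\bf On the number of $p$-regular elements of a finite group, and
Brauer's $k(B)$-problem for principal blocks}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\head{INTRODUCTION AND NOTATION:} Throughout, $p$ is a prime and $G$
is a finite group. We write $G_{p'}$ for the set of $p$-regular
elements of $G,$ $k(G)$ for the number of its conjugacy classes, and
$\ell(G)$ for the number of its $p$-regular classes. The principal
$p$-block is $B_{0}(G).$ It has $k(B_{0}(G))$ ordinary irreducible
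characters and $\ell_{0}(G)$ irreducible Brauer characters. We set
$$m_{p}(G) = \frac{|G_{p'}|}{|G|_{p'}},$$ which is an integer by a
theorem of Frobenius. For a generalized character $\theta$ and a
subset $A$ of $G,$ let $\sigma(A,\theta) = \sum_{g \in
A}|\theta(g)|^{2}.$ Thus $m_{p}(G)$ is the norm $\sigma(G_{p'},1),$
divided by $|G|_{p'}.$ It is also the diagonal entry of
$|G|_{p}C^{-1}$ at the trivial Brauer character, where $C$ is the
Cartan matrix.

\medskip
Robinson proved in [22] and [23] that if $\theta$ is not a multiple
of the regular character, then $\sigma(G \setminus \{1\},\theta)$ is
at least $k(G)-1,$ and at least $|G|/b - 1,$ where $b$ is the largest
irreducible character degree of $G.$ Lower bounds for norms are of
interest because they give upper bounds for numbers of irreducible
characters. The main problem of that kind is Brauer's question
whether $k(B) \leq |D|$ for a block $B$ with defect group $D.$ For
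principal blocks, Murai [20] conjectured a norm inequality which
would answer it, namely $$\ell_{0}(G) \leq m_{p}(G).$$

\medskip
Liu, Willems and Xiong [18] proved Murai's conjecture for symmetric
and alternating groups, and proved a blockwise form of it for cyclic
and tame blocks. Brauer's inequality holds for $p$-solvable groups by
the $k(GV)$-theorem, which was proved for large primes by Robinson
and Thompson [24] and completed in [10]. For arbitrary groups, the
bound of Brauer and Feit [3] is quadratic in $|D|.$ Malle and
Robinson [19] bounded the number of Brauer characters in many blocks
of quasi-simple groups, and pointed out the difficulty of reducing
such questions to those groups. We prove Murai's conjecture here for
every finite group, provided that $p \geq 73.$

\medskip
Equality can occur in the conjecture at every prime. If $G$ is a
Frobenius group with kernel of order $q = p^{f}$ and cyclic
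complement of order $q-1,$ then $|G_{p'}| = 1 + (q-2)q = (q-1)^{2},$
so that $m_{p}(G) = q-1 = \ell_{0}(G).$ Equality also holds for
$\Sym(p),$ for ${\rm PGL}_{2}(q),$ and for direct products of these
groups. Our main result is:

\head{THEOREM 1:} \emph{Let $p \geq 73$ be a prime and let $G$ be any
finite group. Then $$|G_{p'}| \geq \ell_{0}(G)\,|G|_{p'}.$$}

\medskip
This answers Brauer's question for principal blocks at these primes,
in a refined form. We write $g_{p}$ for the $p$-part of $g.$

\head{COROLLARY 2:} \emph{Let $p \geq 73$ and let $P$ be a Sylow
$p$-subgroup of the finite group $G.$ Then
$$k(B_{0}(G)) \leq \frac{1}{|G|}\sum_{g \in G}|C_{G}(g_{p})|_{p} \leq |P|.$$
If $k(B_{0}(G)) = |P|,$ then $P$ is Abelian.}

\head{COROLLARY 3:} \emph{Let $p \geq 73,$ let $V$ be a finite vector
space over $\mathbb{F}_{p},$ and let $H$ be any subgroup of $\GL(V).$
Then $k(HV) \leq |V||H|_{p},$ and
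$$\ell(H) \leq \frac{1}{|H|_{p'}}\sum_{h \in H_{p'}}[V:C_{V}(h)].$$}

\medskip
We do not settle the primes below $73,$ and we do not treat
non-principal blocks. The proof rests on a weighted form of Murai's
inequality for cosets, which behaves well under group extensions
(Lemma 4). The passage from there to primitive groups follows the
pattern familiar from the $k(GV)$-problem. We use the classification
of finite simple groups, but neither the $k(GV)$-theorem nor any
local-global counting conjecture. From now on, $p \geq 73.$

\begin{center}
{\bf COUNTING IN COSETS}
\end{center}

A \emph{$p'$-coset} in a finite group $\Gamma$ is a coset $gN,$ where
$N$ is a subgroup and $g$ is a $p$-regular element normalizing $N.$ A
\emph{weight} is a non-negative real class function on $\Gamma_{p'}.$
For a finite $\Gamma$-set $X,$ let $\ell(gN;X)$ be the number of
$N$-orbits on pairs $(x,\xi),$ where $x \in gN$ is $p$-regular and
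$\xi \in X$ is fixed by $x.$ For a weight $w,$ let
$$\mu(gN;w) = \frac{1}{|N|_{p'}}\sum_{x \in gN \cap \Gamma_{p'}} w(x).$$
We omit $X$ when it is a point, and $w$ when it is $1.$ Thus
$\ell(N)$ keeps its meaning, and $\mu(G) = m_{p}(G).$ We call
$(\Gamma,X,w)$ \emph{good} if $$\ell(gN;X) \leq \mu(gN;w)$$ for every
$p'$-coset $gN$ in $\Gamma.$

\medskip
The following remarks will be used frequently. In them, $H = N\langle
g \rangle,$ and $K$ is a normal subgroup of $H$ contained in $N.$

\medskip
\noindent (1) The number $\mu(gN)$ is a positive integer, so
$\mu(gN;w)$ is at least the minimum of $w$ on $gN.$ For the function
$\theta$ with value $|N|_{p}$ on $H_{p'}$ and $0$ elsewhere is a
generalized character of $H.$ Its mean on $gN$ is $\mu(gN),$ and is
also the algebraic integer $\sum_{\lambda}\langle \theta,\lambda
\rangle\lambda(g),$ summed over the linear characters of $H/N.$

\medskip
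\noindent (2) We have $\mu(gN;w) = \mu(gN/K;w_{K}),$ where $w_{K}(xK)
= \mu(xK;w).$ By (1), $\mu(gN;w) \geq \mu(gN/K;w)$ if $w$ is inflated
from $H/K.$

\medskip
\noindent (3) Each $g$-invariant $\phi \in \IBr(N)$ extends to $H,$
and its extensions are proportional on $gN.$ The other irreducible
Brauer characters of $H$ vanish on $gN.$ So the space of
$N$-invariant functions on the $p$-regular elements of $gN$ is a
direct sum of lines, one for each $g$-invariant $\phi.$ In
particular, $\ell(gN) \leq \ell(N).$

\medskip
\noindent (4) Clearly $\ell(gN) \leq \ell(gN/K)\max_{x}\ell(xK),$
where $x$ runs over the $p$-regular elements of $gN.$ Also $\ell(N)
\leq [N:M]\ell(M)$ for $M \leq N,$ since each simple module of $N$ is
a quotient of the module induced from a simple module of $M$ of no
larger dimension. A subgroup of $\Sym(t)$ has at most $2^{t-1}$
conjugacy classes [16].

\medskip
\noindent (5) If $n$ numbers are all at least $1,$ and all but one
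are at least $n+1,$ then their mean is at least $n.$

\head{LEMMA 4:} \emph{Let $gN,$ $H$ and $K$ be as above, and let bars
denote images in $H/K.$ Let $X$ be an $H$-set, $X'$ an $\bar{H}$-set,
$w$ a weight on $H$ and $u$ a weight on $\bar{H}.$ Suppose that}

(i) \emph{$u(\bar{x})\,\ell(xK;X) \leq \mu(xK;w)$ for each
$p$-regular $x \in gN,$ and}

(ii) \emph{$\ell(yM;X') \leq \mu(yM;u)$ for each $p'$-coset $yM$
contained in $\bar{g}\bar{N}.$}

\noindent \emph{Then $\ell(gN;X \times X') \leq \mu(gN;w).$}

\head{PROOF:} Let $Y$ be the $\bar{H}$-set of $K$-orbits of pairs
$(\xi,\phi)$ with $\xi \in X$ and $\phi \in \IBr(K_{\xi}).$ Let $x
\in gN$ be $p$-regular. Consider the $K$-invariant functions on the
pairs $(z,\xi)$ with $z \in xK$ $p$-regular and $\xi \in X$ fixed by
$z.$ The elements of $xK$ fixing a given $\xi,$ if there are any,
form a $p'$-coset of $K_{\xi}.$ By (3), our space of functions is a
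direct sum of lines indexed by the fixed point set $Y^{\bar{x}}.$
Hence $|Y^{\bar{x}}| = \ell(xK;X).$

\medskip
A subgroup of $\bar{N}$ centralizing $\bar{x}$ permutes these lines
as it permutes $Y^{\bar{x}}.$ So the dimension of its space of
invariants is at most the number of its orbits on $Y^{\bar{x}}.$ We
apply this to the stabilizer of each pair $(\bar{x},\xi'),$ where
$\xi' \in X'$ is fixed by $\bar{x},$ and obtain
$$\ell(gN;X \times X') \leq \ell(\bar{g}\bar{N};Y \times X').$$
Let $\eta$ run through representatives of the $\bar{g}$-stable
$\bar{N}$-orbits on $Y,$ and let $y_{\eta}\bar{N}_{\eta}$ be the
$p'$-coset of elements of $\bar{g}\bar{N}$ fixing $\eta.$ By (ii),
the right hand side above is
$$\sum_{\eta}\ell(y_{\eta}\bar{N}_{\eta};X') \leq
\sum_{\eta}[\bar{N}:\bar{N}_{\eta}]_{p}\,\mu(y_{\eta}\bar{N}_{\eta};u)
= \frac{1}{|\bar{N}|_{p'}}\sum_{\bar{x}}u(\bar{x})|Y^{\bar{x}}|,$$
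where $\bar{x}$ runs over the $p$-regular elements of
$\bar{g}\bar{N}.$ By (i) and (2), this is at most $\mu(gN;w).$

\medskip
Condition (ii) holds if $X'$ and $u$ come from a good triple by way
of a homomorphism of $H$ whose kernel meets $N$ in $K.$ In
particular, \emph{a direct product of good triples is good.} By (1),
condition (ii) also holds if $X'$ is a point and $u$ is a constant
which bounds all the $\ell(yM).$

\medskip
Let $s(x)$ be the number of points moved by a permutation $x.$ For $x
\in \Gamma \wr \Sym(t),$ let $\Delta(x)$ be the set of coordinates
moved by $x.$

\head{LEMMA 5:} \emph{Suppose that $(\Gamma,X,w)$ and
$(\Sym(t),2^{s})$ are good. Let $W$ be a weight on $\Gamma \wr
\Sym(t)$ of the form $$W(x) = W'(x)\prod_{i \notin
\Delta(x)}w(x_{i}),$$ where $W'(x)$ depends only on the component of
$x$ in $\Gamma \wr \Sym(\Delta(x)).$ Let $gN$ be a $p'$-coset in
$\Gamma \wr \Sym(t).$ Suppose that for each $p$-regular $x \in gN,$
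with $\Delta = \Delta(x)$ and $N_{\Delta} = N \cap \Gamma^{\Delta},$
we have
$$2^{|\Delta|}\,\ell(xN_{\Delta};X^{\Delta}) \leq \mu(xN_{\Delta};W').$$
Then $\ell(gN;X^{t}) \leq \mu(gN;W).$}

\head{PROOF:} Let $B = N \cap \Gamma^{t}.$ Apply Lemma 4 to $xB$ and
the weight $2^{-|\Delta|}W,$ taking $K = N_{\Delta}$ and using the
good triple on the fixed coordinates in (ii). This gives
$2^{|\Delta|}\ell(xB;X^{t}) \leq \mu(xB;W).$ Now apply Lemma 4 to
$gN$ with $K = B$ and $u = 2^{s}.$

\medskip
For $t \geq p,$ each coset of $\Alt(t)$ in $\Sym(t)$ contains a
$p$-regular cycle of length at least $t-3.$ We call such an element a
\emph{long cycle}. Its centralizer has order at most $6t.$

\head{PROPOSITION 6:} \emph{$(\Sym(t),2^{s})$ is good for every $t.$}

\head{PROOF:} We use induction on $t.$ Let $gN$ be a $p'$-coset and
$H = N\langle g\rangle.$ If $H$ is intransitive, we use the remark on
direct products. If $H$ is imprimitive with blocks of size $m,$ then
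Lemma 5 applies, since $W' = 2^{m|\Delta|}$ and $\ell(N_{\Delta})
\leq 2^{(m-1)|\Delta|}.$

\medskip
So let $H$ be primitive. If $O_{p'}(N) \neq 1,$ then this subgroup is
transitive, and the mean of $s$ on each of its cosets is $t-1.$ By
convexity, $\mu(gN;2^{s}) \geq 2^{t-1} \geq \ell(N).$ If $N$ is a
$p$-group, then $\ell(N) = 1.$ So we may suppose that $O_{p'}(N) = 1$
and $|N|_{p'} \geq 2.$ Then $t \geq p,$ and by (1) we have
$\mu(gN;2^{s}) \geq 2^{d-1},$ where $d$ is the minimal degree of $H.$

\medskip
By [8, Corollary 3.2], $k(N)$ is at most the number of partitions of
$t.$ That number is at most $2^{t/3-1}$ for $t \geq 73$ (use the
bound $e^{\pi\sqrt{2t/3}}$ for $t \geq 130,$ and tables otherwise).
So we may suppose that $d < t/3.$ By [17, Theorem 2], we then have
$\Alt(m)^{r} \leq H \leq \Sym(m) \wr \Sym(r),$ acting on $r$-tuples
of subsets of a fixed size. Here $m \geq p,$ as $O_{p'}(N) = 1.$ If
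$t \neq m,$ then $d \geq mr,$ while $H$ embeds in $\Sym(mr),$ and the
result follows from (4). If $t = m,$ the conjugates of a long cycle
in $gN$ contribute at least $2^{t-3}/(6t) > k(N)$ to $\mu(gN;2^{s}).$

\begin{center}
{\bf SIMPLE GROUPS}
\end{center}

Suppose that a $p$-regular element $x$ normalizes a direct product
$K$ of non-Abelian simple groups. Choose one factor $S$ from each
cycle of $x$ on the factors, and let $j$ denote the length of that
cycle. An element $y \in xK$ is $p$-regular precisely when each
$y^{j}$ induces a $p$-regular automorphism of the corresponding $S.$
These automorphisms are independently and uniformly distributed in
the cosets $x^{j}S.$ Hence
$$\mu(xK) = \prod_{\rm cycles}|S|_{p}^{j-1}\mu(x^{j}S). \eqno(6)$$
We always have $\mu(gS) \leq |S|_{p}.$ So lower bounds for $\mu(gS),$
valid for all $g,$ may be multiplied over the factors to give a lower
bound for $\mu(xK).$

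\head{LEMMA 7:} \emph{Let $gN$ be a $p'$-coset, and suppose that $g$
normalizes an Abelian Sylow $p$-subgroup $P$ of $N.$ Let $W =
N_{N}(P)/C_{N}(P).$ Then $\mu(gN)$ is the mean of $[P:C_{P}(y)]$ over
$y \in gW.$}

\head{PROOF:} That mean is $\mu(gN_{N}(P)),$ so we must show that
$gN$ and $gN_{N}(P)$ contain the same proportion of $p$-regular
elements. We use induction on the order of $H = N\langle g\rangle.$
Factoring out a central $p$-subgroup multiplies both proportions by
its order, so suppose that $H$ has no such subgroup other than $1.$

\medskip
For $1 \neq z \in P,$ the set $gN \cap C_{H}(z)$ is empty or is a
$p'$-coset of $C_{N}(z).$ In the latter case it meets $N_{H}(P),$ by
the Frattini argument. Its proportion of $p$-regular elements is the
proportion of elements of $gN$ whose $p$-part is $N$-conjugate to
$z.$ By induction, this equals the corresponding proportion for
$gN_{N}(P).$ Since $N_{N}(P)$ controls $N$-fusion in $P,$ summing
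over the classes of such $z$ completes the proof.

\medskip
For a non-Abelian simple group $S,$ we set $b(S) = \ell(S)|\Out(S)|.$
The rank of a group of Lie type will mean the rank of the ambient
algebraic group.

\head{LEMMA 8:} \emph{Let $S$ be simple of Lie type and rank $r$ over
$\mathbb{F}_{q},$ where $q = p^{f},$ and let $g \in \Aut(S)$ be
$p$-regular.}

(a) \emph{We have $\ell(S) \leq q^{r}$ and $|\Out(S)| \leq 6rf.$ In
type $A$ (twisted or not), $b(S) \leq 4fq^{r}.$}

(b) \emph{If $r = 1,$ then $b(S) = (q+1)f$ and $\mu(gS) \geq
35q/36.$}

(c) \emph{If $r \geq 2,$ then $\mu(gS) \geq b(S).$}

\head{PROOF:} The simple modules are labelled by those of the $q^{r}$
restricted weights which are trivial on the centre of the simply
connected group. In type $A,$ if that centre has order $d,$ there are
at most $q^{r-1}\lceil q/d \rceil$ of these, and $|\Out(S)| \leq
2df.$ This gives (a). It also gives $b(S) \leq 2fq(q+2)$ in type
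$A_{2}.$

\medskip
For (b), we use Lemma 7. The elements of $gW$ act on $\mathbb{F}_{q}$
as $a \mapsto ca^{\tau},$ where $\tau$ is a fixed field automorphism
and $c$ runs through a coset of the squares. Such a map has a
non-zero fixed point only if $c$ lies in a certain subgroup of index
at least $p-1$ in $\mathbb{F}_{q}^{\times}.$ This happens for a
proportion at most $2/(p-1) \leq 1/36$ of the maps.

\medskip
For (c), let $h$ be the Coxeter number, $\nu = rh/2$ the number of
positive roots, and $W$ the Weyl group. We may suppose that $g$
normalizes a Borel subgroup $B = UT$ of $S$ and its torus $T.$ Each
$p$-regular element of $gB$ is $U$-conjugate to exactly one $y \in
gT.$ By coprime action, $y$ fixes at most $|C_{U}(y)|$ points in each
$U$-orbit on the Borel subgroups, and there are at most $|W|$ such
orbits. We count each $p$-regular element of $gS$ by means of the
Borel subgroups which it normalizes, and obtain
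$$\mu(gS) \geq \frac{q^{\nu}}{|W|}\cdot\frac{1}{|T|}\sum_{y \in gT}|C_{U}(y)|^{-2}.$$

\medskip
Filter $U$ by the heights of roots. The $j$-th layer is an
$\mathbb{F}_{p}$-space of order $q^{\nu_{j}},$ where $\nu_{j}$ is the
number of roots of height $j.$ The sum of the positive coroots gives
a homomorphism $\mathbb{F}_{p}^{\times} \rightarrow T$ under which
$c$ acts on the $j$-th layer as the scalar $c^{2j}.$ Put $M = (p-1)/2
\geq 36.$ Since distinct eigenspaces are independent, the mean of
$\log_{q}|C_{U}(y)|$ over $gT$ is at most $\epsilon\nu,$ where
$$\epsilon\nu = \frac{1}{M}\sum_{j<h}\nu_{j}\gcd(j,M).$$
The $\nu_{j}$ are non-increasing, so $\epsilon \leq h/72.$ Also the
mean of $\gcd(j,M)$ over any initial segment of the positive integers
is at most the number of divisors of $M,$ which is at most $M/4.$ So
$\epsilon \leq 1/4.$ By convexity, $\mu(gS) \geq
q^{\nu(1-2\epsilon)}/|W|.$

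\medskip
If $h = 3,$ then $\epsilon\nu \leq 1/9,$ and $\mu(gS) \geq q^{25/9}/6
\geq 2fq(q+2).$ If $h \geq 4,$ we use $|W| \leq 2^{\nu} \leq
q^{\nu/6}$ and $\frac{h}{2}(\frac{5}{6}-2\epsilon) \geq \frac{4}{3}.$
These give $\mu(gS) \geq q^{4r/3} \geq 4^{rf}q^{r} \geq 6rfq^{r},$ as
required.

\medskip
We need the following theorem of Alperin [1].

\medskip
\noindent (7) \emph{Let $N \lhd A,$ with $A/N$ a solvable $p'$-group,
and suppose that $A = NC_{A}(P)$ for a Sylow $p$-subgroup $P.$ Then
restriction is a bijection from the irreducible characters of
$B_{0}(A)$ to those of $B_{0}(N),$ and likewise for Brauer
characters.}

\medskip
Let $S$ be a non-Abelian simple group with Sylow $p$-subgroup $P \neq
1.$ We set
$$A_{0}(S) = SC_{\Aut(S)}(P), \quad O = \Aut(S)/A_{0}(S), \quad o = |O|_{p'},
\quad X = \IBr(B_{0}(S)).$$ The group $\Out(S)$ is solvable, and
$A_{0}(S)/S$ is a $p'$-group by a theorem of Gross [11], as $p$ is
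odd. By (7), $O$ acts on $X.$

\medskip
The characteristic function of the $p$-regular elements of $\Aut(S)$
is a combination of characters in the principal block. By (7), those
irreducible characters in that block which are trivial on $S$ are
trivial on $A_{0}(S).$ Hence $w(g) = \mu(gS)$ depends only on the
image of $g$ in $O,$ and defines a weight on $O.$

\head{PROPOSITION 9:} \emph{With this notation, one of the following
holds:}

(A) \emph{$(O,X,w)$ is good, and $4o|X| \leq |P|w(g)$ for all $g \in
O_{p'};$}

(B) \emph{$2o^{2}|X| \leq w(1).$}

\head{PROOF:} As $O$ is solvable, each of its subgroups has at most
$o$ $p$-regular classes. So (A) certainly holds if
$$o|X| \leq w(g) \mbox{ for all } g \in O_{p'}. \eqno(8)$$
Let $k(e,v)$ be the number of $e$-tuples of partitions of total size
$v.$ The sum of the divisors of $j$ is at most $3^{j-1},$ so the
series $\sum_{v}k(e,v)z^{v}$ is dominated, coefficient by
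coefficient, by $(1-3z)^{-e/3}.$ Thus
$$k(e,v) \leq \prod_{i=1}^{v}\frac{e+3i-3}{i}, \quad \mbox{and} \quad
k(e,v) \leq 8^{v} \mbox{ if } e \leq v \eqno(9)$$ (for the second
bound, put $z = 1/6$). The orders of the sporadic groups and the Tits
group are prime to $p,$ so there are five cases to consider.

\step{Case 1: $P$ is cyclic.} Here $|X| = e = [N_{S}(P):C_{S}(P)]
\geq 2,$ and $eo$ divides $p-1.$ A $p'$-coset $gN$ in $O$ has $c =
|N|_{p'}$ $p$-regular elements, so $\ell(gN;X) \leq ec.$ By Lemma 7,
$\mu(gN;w)$ is the mean of $[P:C_{P}(y)]$ over $ec$ distinct
$p$-regular automorphisms $y$ of $P.$ This is at least $ec$ by (5).
Also $w(g) \geq |P|/2,$ so (A) holds.

\medskip
In the remaining cases, $P$ is not cyclic.

\step{Case 2: $S$ is of Lie type in characteristic $p.$} By Lemma
8(c), we may suppose that $S = \PSL_{2}(q),$ where $q = p^{f}$ and $f
\geq 2.$ Then $O = D \times C_{f},$ where $D$ has order $2$ and is
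induced by ${\rm PGL}_{2}(q).$ The set $X$ is labelled by the even
highest weights below $q-1.$ The group $D$ fixes $X$ pointwise, and
each element outside $D$ fixes fewer than $\sqrt{q}$ points.

\medskip
If $gN = D,$ then $\ell(gN;X) = q-1 = \mu(gN;w),$ by Lemma 7. If $N =
1,$ then $\ell(gN;X) < q/2.$ In any other case, $gN$ meets $D$ only
if $N \not\leq D,$ and then $N$ has at most $(|X|+\sqrt{q})/2$ orbits
on $X.$ So $$\ell(gN;X) \leq q/2 + (2f+1)\sqrt{q} \leq 35q/36.$$ Now
(A) follows from Lemma 8(b).

\step{Case 3: $S = \Alt(n).$} Let $v = \lfloor n/p \rfloor \geq 2.$
Then $o \leq 2$ and $\ell_{0}(\Sym(n)) = k(p-1,v),$ so $o|X| \leq
4k(p-1,v).$ If $v \geq p,$ the long cycles give $w(g) \geq |P|/(6n)
\geq 4 \cdot 8^{v},$ and (8) holds.

\medskip
If $v < p,$ the proportion of $p$-singular elements in $\Sym(n)$ is
at most $\sum_{i \leq v}1/(ip) < 0.075.$ So $w(g) \geq 0.85p^{v},$
and (8) follows from (9) when $v \geq 3.$ If $v = 2$ and $n \geq
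2p+2,$ then $o = 1,$ and $|X| = k(p-1,2)$ by (7). If $n$ is $2p$ or
$2p+1,$ then $B_{0}(\Sym(n))$ has $p(p+3)/2$ ordinary characters, of
which $(p-1)/2$ split on $S.$ So $|X| \leq (p^{2}+6p-3)/4.$ In both
cases (8) holds.

\medskip
Now let $S$ be of Lie type in characteristic other than $p,$ and let
$\hat{S}$ be its group of inner-diagonal automorphisms. We use the
following facts from [4], [6] and [9] (compare [19]). Let $W$ be the
relative Weyl group of a Sylow torus attached to $p.$ The unipotent
characters in $B_{0}(\hat{S})$ form a basic set, and are parametrized
by the irreducible characters of $W,$ so $\ell_{0}(\hat{S}) = k(W).$
If $S$ is classical, then $W$ is a symmetric group, or is $G(e,1,v)$
or $G(e,2,v)$ with $e$ dividing $p-1.$ If $P$ is Abelian, then
$\hat{S} \leq A_{0}(S)$ and $W = N_{S}(P)/C_{S}(P),$ and $W$ acts on
$P/\Phi(P)$ by the reduction of its irreducible reflection
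representation.

\step{Case 4: $P$ is Abelian, of rank $v \geq 2.$} Then $|X| = k(W).$
Let $d_{1},\ldots,d_{v}$ be the degrees of $W.$ We may take $g$ to
normalize $P,$ and lift the action of $W\langle g\rangle$ to
characteristic zero. By Solomon's theorem on invariant differential
forms [25], the mean over $y \in gW$ of $z^{\dim \ker(y-1)}$ is
$\prod_{i \in I}(z+d_{i}-1)/d_{i},$ where $I$ indexes the basic
invariants on which $g$ has eigenvalue $1.$ Putting $z = 0$ and using
Lemma 7, we find that $$w(g) \geq p^{v}\prod_{i=1}^{v}(1-1/d_{i}).$$

\medskip
Let $\gamma$ be the index of $\mathbb{C}^{\times}W$ in the normalizer
of $W$ in $\GL_{v}(\mathbb{C}).$ The inverse image in
$N_{\Aut(S)}(P)/C_{\Aut(S)}(P)$ of a Hall $p'$-subgroup of $O$ lifts
to that normalizer, and contains at most $p-1$ scalars. So $o \leq
\gamma(p-1)/|Z(W)|,$ and (8) will follow from
$$\tau := \frac{\gamma\, k(W)}{|Z(W)|} \leq p^{v-1}\prod_{i=1}^{v}(1-1/d_{i}). \eqno(10)$$

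\medskip
The normalizers are given in [5, Proposition 3.13]. For our groups,
$\gamma \leq 2,$ except that $\gamma = 6$ for $G(4,2,2)$ and
$G(2,2,4).$ For $e \geq 5,$ the normalizer of $G(e,1,v)$ or
$G(e,2,v)$ is $\mathbb{C}^{\times}G(e,1,v).$ For exceptional $S,$ the
tables in [4] show that $k(W) \leq 112,$ and that $k(W/Z(W)) \leq 5$
if $v = 2.$

\medskip
Suppose that $S$ is exceptional, or $W$ is symmetric, or $e \leq 4.$
For $v = 2,$ we have $\tau \leq 15,$ the largest value coming from
$G(4,2,2).$ For $v \geq 3,$ we have $\tau \leq 24 \cdot 4^{v-1},$
using (9). The right hand side of (10) is at least $p^{v-1}2^{-v},$
so (10) holds.

\medskip
If $e \geq 5,$ then every $d_{i}$ is at least $e.$ For $v = 2,$
$\tau$ is $(e+3)/2$ or $(e+6)/2,$ which is less than $0.64p.$ For $v
\geq 3,$ (9) gives $\tau \leq 4\prod_{i=2}^{v}(e+3i-3)/i.$ We have
$$\textstyle\frac{2}{3}(e+3)(e+6) \leq p^{2}(1-1/e)^{3},$$ as is seen
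by treating $e \leq 30$ and $30 < e < p$ separately. Each factor with
$i \geq 4$ is less than $0.8p.$ So (10) holds again.

\step{Case 5: $P$ is non-Abelian.} Then $S$ is classical, and $W$ is
$\Sym(v),$ $G(e,1,v)$ or $G(e,2,v),$ with $v \geq p.$ We have $|P|
\geq p^{v-1},$ and the natural module has dimension $n \leq p(v+1).$
As $[\hat{S}:S] \leq n,$ (9) gives $|X| \leq 2n8^{v}.$ By [2, Theorem
1.1], the proportion of $p$-regular elements in $S$ is at least
$1/(2n),$ so $w(1) \geq p^{v-1}/(2n).$ Since $v \geq p \geq 73,$ (B)
will follow if we show that $o \leq 2np.$

\medskip
Write $\hat{S} = {\bf G}^{F},$ with ${\bf G}$ adjoint. Let $\varphi$
be the standard Frobenius map over the prime field, commuting with
$F$ and acting as a power map on a maximal torus ${\bf T}.$ A Sylow
$p$-subgroup of ${\bf G}^{F}$ normalizes an $F$-stable maximal torus
[26, II.5.19]. After twisting $F$ by a $\varphi$-fixed element of
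$N_{\bf G}({\bf T}),$ we may therefore suppose that $P \leq M =
N_{\bf G}({\bf T})^{F}.$ Then $\varphi$ still acts on $\hat{S},$ and
$\hat{S}\langle\varphi\rangle$ has index at most $2$ in $\Aut(S).$

\medskip
Let $\psi$ be the $p'$-part of the automorphism $\varphi^{p-1}$ of
$\hat{S},$ and let $R = O_{p'}({\bf T}^{F}).$ Then $\psi$ centralizes
both $O_{p}({\bf T}^{F})$ and $M/{\bf T}^{F},$ so it centralizes
$M/R.$ Thus $P$ stabilizes the coset $R\psi,$ and so centralizes one
of its elements. Hence $\psi \in \hat{S}A_{0}(S),$ and $o \leq
2n(p-1).$ The proposition is proved.

\begin{center}
{\bf LINEAR GROUPS}
\end{center}

For a finite $\mathbb{F}_{p}$-space $V$ and $x \in \GL(V),$ we set
$\delta(x) = \delta_{V}(x) = [V:C_{V}(x)].$

\medskip
We first recall the structure of a primitive irreducible subgroup $L$
of $\GL(U),$ where $U$ is a finite $\mathbb{F}_{p}$-space. Let $Z$ be
a maximal Abelian normal subgroup of $L,$ let $C = C_{L}(Z),$ and let
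$F = F^{*}(C).$ Every non-trivial normal subgroup of $L$ meets $F$
non-trivially. The subalgebra spanned by $F$ is simple, with centre
$\mathbb{F}_{q},$ say, where $q = p^{f}.$ We have $Z = Z(F) \leq
\mathbb{F}_{q}^{\times},$ and $L/C$ is cyclic of order dividing $f.$
Further, $$F/Z = T_{1} \times \ldots \times T_{d},$$ where each
$T_{i}$ is either non-Abelian simple, or is an elementary Abelian
$p'$-group carrying a non-degenerate alternating form. Each $T_{i}$
gives an absolutely irreducible tensor factor of dimension $n_{i}
\geq 2$ over $\mathbb{F}_{q},$ with $|T_{i}| = n_{i}^{2}$ in the
Abelian case. With $Q_{i} = q^{n_{i}},$ we have $$|U| \geq
q^{n_{1}\cdots n_{d}} \geq Q_{1}\cdots Q_{d}.$$

\medskip
Let $O_{i}$ be $\Out(T_{i})$ or ${\rm Sp}(T_{i}),$ as appropriate.
Then $C/F$ embeds in an extension of $\prod O_{i}$ by a subgroup of
$\Sym(d).$ Let $o_{i}$ be the maximum of $\ell(J)$ for $J \leq
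O_{i},$ and let $b_{i} = \ell(T_{i})|O_{i}|.$ Set $\beta_{i} = o_{i}$
if $T_{i}$ is of Lie type in characteristic $p,$ and $\beta_{i} =
\ell(T_{i})o_{i}$ otherwise.

\medskip
We use the following information about a simple factor $T = T_{i},$
where $n = n_{i}$ and $Q = Q_{i}.$ The bounds on $n$ and $Q$ come
from [15, Sections 5.3 and 5.4].

\medskip
\noindent (11) If $T = \Alt(m)$ with $m \geq 9,$ then $n \geq m-2$
and $b(T) \leq 2^{m}.$

\medskip
\noindent (12) If $T$ is of Lie type and rank $r$ over the field of
order $q_{1} = p^{f_{1}},$ then $n \geq r+1$ and $Q \geq
q_{1}^{r+1}.$ Outside type $A,$ we have $Q \geq q_{1}^{2r}.$

\medskip
\noindent (13) If $T$ is of Lie type and rank $r$ in another
characteristic, put $R = q_{1}^{r},$ where $q_{1}$ is the order of
the field (its square root for Suzuki and Ree groups). Then $k(T)
\leq 27.2R$ by [7, Theorem 1.1], and $|\Out(T)| \leq 6\log_{2}R.$ So
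$2b(T) \leq 327R\log_{2}R.$ The Landazuri--Seitz bounds give $R \leq
2n+1,$ except for $\PSL_{2}(9),$ $\PSL_{3}(4)$ and $\PSU_{4}(3),$
where $R \leq 5n.$ By the order formulae, each prime divisor of $|T|$
is at most $2R.$ So $R \geq 37$ if $p$ divides $|T|.$

\head{LEMMA 10:} \emph{We have $2f\beta_{i} \leq Q_{i}^{1/2}$ and
$8fb_{i} \leq Q_{i}$ for each $i,$ and $$8[L:F]\,\ell(F/Z) \leq
|U|.$$}

\head{PROOF:} We drop the subscript $i.$ In the situation of (12),
put $\lambda = \log_{p}Q.$ Then $f$ and $f_{1}$ are at most $y =
\lambda/(r+1).$ By Lemma 8(a), $2f|O| \leq 3\lambda^{2} \leq
Q^{1/2}.$ In type $A,$ we have $8fb \leq 32y^{2}Q/p^{y} \leq Q.$ In
the other types, $8fb \leq 12\lambda^{2}Q^{1/2} \leq Q.$

\medskip
In all other cases, it suffices to show that $2\beta \leq 73^{n/2}$
and $8b \leq 73^{n}.$ Both follow if $2b \leq 73^{n/2}.$ For Abelian
$T,$ the orders of the symplectic groups give this last inequality
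unless $n$ is $4$ or $8$ (for $n \geq 16,$ use $b \leq
n^{3+2\log_{2}n}$). For $n = 4,$ we have $o \leq 32,$ as ${\rm
Sp}_{4}(2) \cong \Sym(6).$ For $n = 8,$ we have $o \leq 51840,$ the
largest order of a proper subgroup of ${\rm Sp}_{6}(2).$ The two
required inequalities hold in both cases.

\medskip
If $T$ is simple and $n \geq 5,$ then $2b \leq 73^{n/2}$ by (11) and
(13), since $b \leq 388$ for the sporadic groups, the Tits group and
the smaller alternating groups. If $n \leq 4,$ then $T$ is a
$p'$-group. By Blichfeldt's classification, it is one of $\Alt(5),$
$\Alt(6),$ $\Alt(7),$ $\PSL_{2}(7)$ and $\PSU_{4}(2).$ So $b \leq
40,$ and $b = 10$ if $n = 2.$

\medskip
Finally, $8[L:F]\ell(F/Z) \leq 8f\,d!\prod b_{i}.$ This is at most
$q$ if $d = 0.$ Otherwise it is at most $d!\,8^{1-d}\prod Q_{i},$
which is at most $|U|,$ because $\prod n_{i} - \sum n_{i} \geq
2^{d}-2d.$

\head{PROPOSITION 11:} \emph{$(\GL(V),\delta)$ is good for every
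finite $\mathbb{F}_{p}$-space $V.$}

\head{PROOF:} We use induction on $\dim V.$ Let $gN$ be a $p'$-coset
with $N \neq 1,$ and let $H = N\langle g\rangle.$ Suppose first that
$V$ has a proper non-zero $H$-submodule $V_{1}.$ The kernel of $H
\rightarrow \GL(V_{1}) \times \GL(V/V_{1})$ is a $p$-subgroup of $N.$
Factoring it out does not change $\ell(gN),$ and does not increase
$\mu(gN;\delta).$ Since $\delta_{V} = \delta_{V_{1}}\delta_{V/V_{1}}$
on $p$-regular elements, the result follows by induction. So we may
suppose that $H$ is irreducible.

\step{Step 1: $H$ is imprimitive.} Then $V = U^{t}$ and $H \leq L \wr
\Sym(t),$ where $t \geq 2$ and $L$ is the primitive group induced on
$U$ by its stabilizer. We check the condition of Lemma 5. Let $x \in
gN$ be $p$-regular, and choose one coordinate in each of its $c$
non-trivial cycles. The products below are over these cycles, and $j$
denotes the length of a cycle. We have $$W'(x) = \prod
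|U|^{j-1}\delta_{U}(x^{j}).$$ Put $K = N_{\Delta} \cap F^{t}$ and $A
= N_{\Delta} \cap Z^{t},$ and let $y \in xN_{\Delta}$ be $p$-regular.

\medskip
The projections of $K/A$ to the coordinates are subnormal in $F/Z.$
So $K/A$ is the direct product of an Abelian group and some
diagonally embedded simple groups with disjoint supports. Each
$y$-orbit of these simple groups contains one whose support meets a
chosen coordinate. Counting $y$-invariant Brauer characters, we find
that $\ell(yK/A) \leq \ell(F/Z)^{c}.$ As $A$ is central in $K,$ (4)
gives $$\ell(yK) \leq |C_{A}(y)|\,\ell(F/Z)^{c}.$$

\medskip
Taking $j$-th powers at the chosen coordinates maps $C_{A}(y)$ onto a
subgroup $D$ of $Z^{c}.$ As $Z$ is cyclic, $|D| \geq |C_{A}(y)|/\prod
j.$ For $p$-regular $z \in yK,$ the powers $z^{j}$ at the chosen
coordinates give an element $z'$ of $\GL(U^{c})$ which centralizes
$D.$ By induction, the mean of $\delta_{U^{c}}$ on $z'D$ is at least
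$|D|.$ Averaging over the cosets $zC_{A}(y)$ and using Lemma 10, we
obtain
$$\mu(yK;W') \geq |C_{A}(y)|\prod\frac{|U|^{j-1}}{j} \geq
|C_{A}(y)|\prod\frac{2^{j}|U|}{8} \geq 2^{|\Delta|}[L:F]^{c}\ell(yK).$$

\medskip
Each element of $xN_{\Delta}/K$ has centralizer of order at most
$[L:F]^{c}$ in $N_{\Delta}/K.$ The number of classes in a coset is
the mean order of a centralizer. So Lemma 4 applies to $xN_{\Delta},$
with the constant $u = [L:F]^{c},$ and gives the condition of Lemma
5.

\medskip
From now on, $H = L$ is primitive on $V = U.$ We put $K = N \cap F
\neq 1$ and $A = N \cap Z.$ For $p$-regular $x \in gN,$ we put $a(x)
= |C_{A}(x)| = \ell(xA).$

\medskip
Let $J$ be a normal $p'$-subgroup of $L$ with $A \leq J \leq F.$ For
$y \in xJ,$ the fixed spaces of the elements of $yC_{A}(x)$ are
distinct eigenspaces of $y.$ So the mean of $\dim C_{U}(y)$ over $xJ$
is at most $\dim U/a(x).$ Suppose that this mean is also at most
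$\frac{1}{2}\dim U,$ and that $|U|^{1/2} \geq \max(p,a(x)).$ Then, by
convexity,
$$\mu(xJ;\delta) \geq |U|^{1-1/\max(2,a(x))} \geq \textstyle\frac{1}{2}a(x)|U|^{1/2}. \eqno(14)$$
(The last step is clear for $a(x) \leq 3,$ and $a^{1-2/a} \geq a/2$
for $a \geq 4.$)

\step{Step 2: $F = Z.$} Then $C = Z,$ so $L/Z$ is cyclic of order
dividing $f.$ If $x \in Z,$ then $\mu(xA;\delta) \geq |A|$ by (5). If
$x \notin Z,$ then $x$ induces a non-trivial automorphism of
$\mathbb{F}_{q}.$ Hence $f \geq 2,$ $a(x) < \sqrt{q},$ and each
element of $xA$ has fixed space of dimension at most $\frac{1}{2}\dim
U.$ So (14) gives $\mu(xA;\delta) \geq (f+1)a(x).$ We apply Lemma 4,
with $u = 1$ on $Z$ and $u = f+1$ elsewhere. Condition (ii) holds by
(5).

\step{Step 3: $F \neq Z$ and $J = O_{p'}(K) \neq 1.$} Guralnick and
Mar\'oti [12, Theorem 1.1] proved that if a normal subgroup has no
trivial composition factor on $U,$ then the mean dimension of the
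fixed spaces on each of its cosets is at most $\frac{1}{2}\dim U.$
This applies to $J.$ Also $|U| \geq q^{2},$ and $a$ is constant on
$xK.$ So by (14), $$\mu(xK;\delta) \geq
\textstyle\frac{1}{2}a(x)|U|^{1/2}\mu(xK).$$

\medskip
By (2), (6) and Lemma 8, $\mu(xK)$ is at least the product of the
$\ell(T_{i})$ over those $T_{i} \leq KZ/Z$ which are of Lie type in
characteristic $p.$ Every subgroup of $L/F$ has at most $u =
f2^{d-1}\prod o_{i}$ $p$-regular classes. By (4) and Lemma 10,
$$u\,\ell(xK) \leq a(x)\mu(xK)\,f2^{d-1}\prod\beta_{i} \leq
\textstyle\frac{1}{2}a(x)\mu(xK)|U|^{1/2}.$$ So Lemma 4 applies with
this constant $u.$

\step{Step 4: $O_{p'}(K) = 1.$} After renumbering, we may identify
$K$ with $T_{1} \times \ldots \times T_{v},$ where these factors are
simple of order divisible by $p.$ The normal subgroup $C_{N}(K)$ of
$L$ meets $F$ trivially, so it is trivial, and $N/K$ embeds in
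$\Out(K).$ By Lemma 4, with $u = 2^{v-1}\prod_{i \leq v}|O_{i}|,$ it
is enough to prove that
$$\mu(xK;\delta) \geq 2^{v-1}b_{1}\cdots b_{v}. \eqno(15)$$

\medskip
Suppose first that $K = \Alt(m),$ and let $y \in xK$ induce a long
cycle. Three $K$-conjugates of $y$ generate a group containing $K.$
(Two of them give the alternating group on the support of the cycle,
and a third covers the remaining points.) So $\delta(y) \geq
|U|^{1/3} \geq 4^{m-2}.$ The conjugates of $y$ contribute at least
$4^{m-2}/(6m) > 2^{m}$ to $\mu(xK;\delta),$ and (15) holds.

\medskip
In the other cases, put $\gamma_{i} = 4f_{i}$ if $T_{i}$ is of Lie
type over the field of order $p^{f_{i}},$ and $\gamma_{i} = 2b_{i}$
otherwise. By (6) and Lemma 8, $\prod b_{i} \leq
\mu(xK)\prod(\gamma_{i}/2).$ Let $T = T_{j}$ be a factor of $K$ with
$n_{j}$ least. If a $p$-regular $y \in xK$ centralizes $T,$ then $yz$
is $p$-regular and does not centralize $T,$ for each non-identity
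$p$-regular $z \in T.$ So at least half of the $p$-regular elements
$y$ of $xK$ fail to centralize $T.$ Thus (15) will follow if each
such $y$ satisfies
$$\delta(y) \geq \gamma_{1}\cdots\gamma_{v}. \eqno(16)$$

\medskip
Put $\alpha = m-1$ if $T = \Alt(m),$ and $\alpha = 2r+3$ if $T$ is of
Lie type and rank $r.$ By results of Guralnick and Saxl [13], which
sharpen those of [14], any non-trivial automorphism of $T$ has
$\alpha$ conjugates under $T$ which generate a group containing $T.$
As $C_{U}(T) = 0,$ we have $\delta(y) \geq |U|^{1/\alpha}$ if $y$
normalizes $T.$

\medskip
If $y$ does not normalize $T,$ choose generators $z_{1},z_{2}$ of
$T.$ Then $[y,z_{1}]$ and $[y,z_{2}]$ generate a subgroup of $T
\times T^{y}$ which projects onto both factors. By the tensor
decomposition, its fixed space has dimension at most $\frac{1}{4}\dim
U.$ It lies in a group generated by three conjugates of $y,$ so
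$\delta(y) \geq |U|^{1/4} \geq |U|^{1/\alpha}$ in this case too.

\medskip
Suppose that $v \geq 2.$ From (11), (12) and (13), with $m \geq 73$
and $R \geq 37,$ we have $\alpha \leq 5n_{j}/2,$ and $\gamma_{i} \leq
Q_{i}^{1/5}$ for each $i \leq v.$ Since $n_{j}$ is least, $\prod_{i
\neq j}n_{i} \geq \frac{1}{2}\sum_{i}n_{i},$ where $i \leq v.$ Hence
$|U|^{1/\alpha} \geq \prod_{i \leq v}Q_{i}^{1/5},$ and (16) holds.

\medskip
Finally, let $v = 1.$ In the situation of (12), we have
$|U|^{1/\alpha} \geq q_{1}^{2/5} \geq 4f_{1}.$ In the situation of
(13), the integer $\log_{p}\delta(y)$ is at least $$\frac{R-1}{4r+6}
\geq \frac{R-1}{4\log_{2}R+6}.$$ It is also at least $3,$ since $r
\leq 2$ when $37 \leq R < 64.$ We use the bound $3$ when $R \leq
150,$ and the displayed bound when $R > 150.$ Either way, $\delta(y)
\geq 327R\log_{2}R \geq \gamma_{1}.$ This proves (16), and the
proposition.

\begin{center}
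{\bf PROOF OF THEOREM 1}
\end{center}

Neither $\ell_{0}(G)$ nor $m_{p}(G)$ changes when we factor out
$O_{p'}(G),$ so we suppose that $O_{p'}(G) = 1.$ Let $Q = O_{p}(G),$
$V = Q/\Phi(Q)$ and $F = F^{*}(G).$ Then $$F/Q = S_{1} \times \ldots
\times S_{t},$$ where each $S_{i}$ is non-Abelian simple of order
divisible by $p.$ Let $O_{i},$ $o_{i},$ $X_{i}$ and $w_{i}$ now
denote the objects attached to $S_{i}$ in Proposition 9, and let $P$
be a Sylow $p$-subgroup of $F.$

\medskip
Let $D$ be the normal subgroup consisting of the elements of $G$
which centralize $V,$ normalize each $S_{i},$ and induce on it an
element of $A_{0}(S_{i}).$ Then $F \leq D.$ A $p$-regular element
which centralizes $V$ and $F/Q$ centralizes $F,$ and so is trivial.
Hence $C_{D}(F/Q) = Q,$ and $D/F$ embeds in the solvable $p'$-group
$\prod A_{0}(S_{i})/S_{i}.$ Each coset of $F$ in $D$ contains a
$p$-regular element which centralizes $P/Q.$ That element centralizes
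$V,$ hence $Q,$ and hence $P.$ So $D = FC_{D}(P).$

\medskip
By (7), and since $F = QC_{F}(Q),$ we may identify $\IBr(B_{0}(D))$
with $X = \prod X_{i}$ as a set acted on by $\Gamma = G/D.$ By
Clifford theory, at most $\ell(\Gamma_{\xi})$ irreducible Brauer
characters of $G$ lie over $\xi \in X.$ Thus
$$\ell_{0}(G) \leq \ell(\Gamma;X). \eqno(17)$$

\medskip
The group $\Gamma$ embeds in the direct product of $\GL(V)$ and
wreath products $O \wr \Sym(n),$ one for each isomorphism type $S$
occurring among the $S_{i},$ where $n$ is its multiplicity. On such a
wreath product we use the weight $$W_{S}(x) = \prod_{\rm
cycles}|S|_{p}^{j-1}w(x^{j}).$$ For $p$-regular $z \in G,$ we have
$\mu(zQ) = [Q:C_{Q}(z)] \geq \delta_{V}(z).$ So (2) and (6) give
$$m_{p}(G) \geq \mu\Big(\Gamma;\,\delta_{V}\prod_{S}W_{S}\Big). \eqno(18)$$

\medskip
We claim that $(O \wr \Sym(n),\IBr(B_{0}(S))^{n},W_{S})$ is good when
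$S$ satisfies (A). In the notation of Lemma 5, let $x$ have $c$
non-trivial cycles. The group $N_{\Delta}\langle x\rangle$ is
solvable, so it has a Hall $p'$-subgroup $M\langle x\rangle,$ where
$M \leq N_{\Delta}$ is normalized by $x.$ Each $p$-regular element of
$xN_{\Delta}$ is conjugate into $xM,$ and each element of $xM$ has
centralizer of order at most $o^{c}$ in $M.$ So $\ell(xN_{\Delta})
\leq o^{c}.$ Each element of $xN_{\Delta}$ fixes at most
$\ell_{0}(S)^{c}$ points of $\IBr(B_{0}(S))^{\Delta}.$ By (A), a
cycle of length $j \geq 2$ contributes a factor of at least
$2^{j}o\,\ell_{0}(S)$ to $W'.$ So Lemma 5 applies, and the claim
follows.

\medskip
We may now write $\Gamma \leq \Gamma_{A} \times \Gamma_{B}$ and $X =
X_{A} \times X_{B},$ and write the weight in (18) as $w_{A}w_{B}.$
Here the first factor collects $\GL(V)$ and the types $S$ which
satisfy (A), and the second collects the other types, which satisfy
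(B). By the claim and Proposition 11, $(\Gamma_{A},X_{A},w_{A})$ is
good.

\medskip
Let $I$ be the set of indices $i$ belonging to $\Gamma_{B}.$ For $i
\in I,$ let $\Omega_{i}$ be the set of $o_{i}$ cosets of a Sylow
$p$-subgroup of $O_{i}.$ Let $\pi$ be the permutation character of
$\Gamma_{B}$ on $\Omega = \prod_{i \in I}\Omega_{i}.$ For $p$-regular
$x,$ a cycle of length $j$ through $i$ contributes a factor $o_{i}$
to $\pi(x)$ if $x^{j}$ is trivial in $O_{i},$ and a factor $0$
otherwise. In the first case, its contribution to $w_{B}(x)$ is at
least $w_{i}(1)^{j}.$ Hence $w_{B} \geq C\pi,$ where
$$C = \prod_{i \in I}\frac{w_{i}(1)}{o_{i}} \geq 2^{|I|}\,|\Omega|\,|X_{B}|,$$
the last inequality being (B).

\medskip
Let $\Lambda$ be the stabilizer in $\Gamma$ of a point of $\Omega,$
and let $K = \Lambda \cap \Gamma_{B}.$ Then $K$ is an extension of a
$p$-group by a subgroup of $\Sym(I),$ so $\ell(K) \leq 2^{|I|}.$ Also
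$\Lambda/K$ embeds in $\Gamma_{A}.$ By (18) and (2),
$$m_{p}(G) \geq C\mu(\Gamma;\pi w_{A}) \geq C\mu(\Lambda;w_{A}) \geq
C\mu(\Lambda/K;w_{A}) \geq C\ell(\Lambda/K;X_{A}).$$ On the other
hand, applying (4) to the stabilizers of points of $X_{A}$ gives
$$\ell(\Gamma;X) \leq |X_{B}|\,\ell(\Gamma;X_{A}) \leq
|X_{B}|\,|\Omega|\,\ell(\Lambda;X_{A}) \leq
2^{|I|}|X_{B}|\,|\Omega|\,\ell(\Lambda/K;X_{A}).$$ With (17), these
show that $\ell_{0}(G) \leq m_{p}(G),$ and the theorem is proved.

\head{PROOF OF COROLLARY 2:} The deduction of Brauer's inequality is
due to Murai. Let $z$ run through representatives of the classes of
$p$-elements of $G.$ By Brauer's second and third main theorems and
Theorem 1,
$$k(B_{0}(G)) = \sum_{z}\ell_{0}(C_{G}(z)) \leq
\sum_{z}|C_{G}(z)|_{p}\,\frac{|C_{G}(z)_{p'}|}{|C_{G}(z)|}.$$ The
last fraction is the proportion of elements of $G$ whose $p$-part is
conjugate to $z.$ This gives both inequalities. If $k(B_{0}(G)) =
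|P|,$ then every class of $p$-elements has size prime to $p.$ By a
theorem of Navarro and Tiep [21], this forces $P$ to be Abelian when
$p \neq 3,5.$

\head{PROOF OF COROLLARY 3:} The group $HV$ has only one $p$-block,
since $V$ is a self-centralizing normal $p$-subgroup. So the first
assertion follows from Corollary 2. The second is the case $g = 1$ of
Proposition 11.

\medskip
\begin{center}
{\bf REFERENCES}
\end{center}

\noindent [1] Alperin, J.L., \emph{Isomorphic blocks}, Journal of
Algebra, {\bf 43}, (1976), 694--698.

\medskip\noindent [2] Babai, L., P\'alfy, P.P., Saxl, J., \emph{On
the number of $p$-regular elements in finite simple groups}, LMS
Journal of Computation and Mathematics, {\bf 12}, (2009), 82--119.

\medskip\noindent [3] Brauer, R., Feit, W., \emph{On the number of
irreducible characters of finite groups in a given block}, Proc. Nat.
Acad. Sci. USA, {\bf 45}, (1959), 361--365.

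\medskip\noindent [4] Brou\'e, M., Malle, G., Michel, J.,
\emph{Generic blocks of finite reductive groups}, Ast\'erisque, {\bf
212}, (1993), 7--92.

\medskip\noindent [5] Brou\'e, M., Malle, G., Michel, J.,
\emph{Towards spetses I}, Transformation Groups, {\bf 4}, (1999),
157--218.

\medskip\noindent [6] Cabanes, M., Enguehard, M., \emph{On unipotent
blocks and their ordinary characters}, Inventiones Mathematicae, {\bf
117}, (1994), 149--164.

\medskip\noindent [7] Fulman, J., Guralnick, R.M., \emph{Bounds on
the number and sizes of conjugacy classes in finite Chevalley groups
with applications to derangements}, Trans. Amer. Math. Soc., {\bf
364}, (2012), 3023--3070.

\medskip\noindent [8] Garonzi, M., Mar\'oti, A., \emph{On the number
of conjugacy classes of a permutation group}, Journal of
Combinatorial Theory A, {\bf 133}, (2015), 251--260.

\medskip\noindent [9] Geck, M., Hiss, G., \emph{Basic sets of Brauer
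characters of finite groups of Lie type}, J. Reine Angew. Math., {\bf
418}, (1991), 173--188.

\medskip\noindent [10] Gluck, D., Magaard, K., Riese, U., Schmid, P.,
\emph{The solution of the $k(GV)$-problem}, Journal of Algebra, {\bf
279}, (2004), 694--719.

\medskip\noindent [11] Gross, F., \emph{Automorphisms which
centralize a Sylow $p$-subgroup}, Journal of Algebra, {\bf 77},
(1982), 202--233.

\medskip\noindent [12] Guralnick, R.M., Mar\'oti, A., \emph{Average
dimension of fixed point spaces with applications}, Advances in
Mathematics, {\bf 226}, (2011), 298--308.

\medskip\noindent [13] Guralnick, R.M., Saxl, J., \emph{Generation of
finite almost simple groups by conjugates}, Journal of Algebra, {\bf
268}, (2003), 519--571.

\medskip\noindent [14] Hall, J.I., Liebeck, M.W., Seitz, G.M.,
\emph{Generators for finite simple groups, with applications to
linear groups}, Quart. J. Math. Oxford, {\bf 43}, (1992), 441--458.

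\medskip\noindent [15] Kleidman, P., Liebeck, M.W., \emph{The
subgroup structure of the finite classical groups}, Cambridge
University Press, (1990).

\medskip\noindent [16] Liebeck, M.W., Pyber, L., \emph{Upper bounds
for the number of conjugacy classes of a finite group}, Journal of
Algebra, {\bf 198}, (1997), 538--562.

\medskip\noindent [17] Liebeck, M.W., Saxl, J., \emph{Minimal degrees
of primitive permutation groups, with an application to monodromy
groups of covers of Riemann surfaces}, Proc. London Math. Soc., {\bf
63}, (1991), 266--314.

\medskip\noindent [18] Liu, Y., Willems, W., Xiong, H., \emph{A
generalization of Murai's conjecture}, Osaka Journal of Mathematics,
{\bf 61}, (2024), 107--119.

\medskip\noindent [19] Malle, G., Robinson, G.R., \emph{On the number
of simple modules in a block of a finite group}, Journal of Algebra,
{\bf 475}, (2017), 423--438.

\medskip\noindent [20] Murai, M., \emph{A note on the number of
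irreducible characters in a $p$-block of a finite group}, Osaka
Journal of Mathematics, {\bf 21}, (1984), 387--398.

\medskip\noindent [21] Navarro, G., Tiep, P.H., \emph{Abelian Sylow
subgroups in a finite group}, Journal of Algebra, {\bf 398}, (2014),
519--526.

\medskip\noindent [22] Robinson, G.R., \emph{A bound on norms of
generalized characters with applications}, Journal of Algebra, {\bf
212}, (1999), 660--668.

\medskip\noindent [23] Robinson, G.R., \emph{On the minimal norm of a
non-regular generalized character of an arbitrary finite group},
arXiv:0902.1312, (2009).

\medskip\noindent [24] Robinson, G.R., Thompson, J.G., \emph{On
Brauer's $k(B)$-problem}, Journal of Algebra, {\bf 184}, (1996),
1143--1160.

\medskip\noindent [25] Solomon, L., \emph{Invariants of finite
reflection groups}, Nagoya Mathematical Journal, {\bf 22}, (1963),
57--64.

\medskip\noindent [26] Springer, T.A., Steinberg, R., \emph{Conjugacy
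classes}, in Lecture Notes in Mathematics, {\bf 131}, Springer,
(1970), 167--266.
\end{document}
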